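\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]

\def\C{\mathbb{C}}
\def\L{{\mathcal L}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\e{\varepsilon}
\def\bb{\mathbf{b}}
\def\bk{\mathbf{k}}
\def\le{\leqslant}
\def\ge{\geqslant}
\let\phi\varphi
\def\lpw{\L_p^w(G)}
\def\supp{\operatorname{supp}}
\def\rad{\operatorname{rad}}
\def\spr{\operatorname{spr}}

\begin{document}

\title{SEMISIMPLICITY OF WEIGHTED ALGEBRAS $\L_p^w(G)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Beurling algebra $\L_1^w(G)$ on a discrete group is known to be semisimple if
the weight is symmetric or the group is maximally almost periodic (Dales and
Lau, 2005). It has been an open question whether this holds for every weight on
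every group. We prove that it does. More generally, every weighted convolution
algebra $\lpw$, $1\le p<\infty$, on a discrete group is semisimple. On locally
compact groups we prove the same for algebras contained in $\L_1(G)$, and hence
for all Beurling algebras with $w\ge1$ and all Beurling algebras on amenable groups.
\end{abstract}

\maketitle

\section{Radical and spectral radius}\label{sec-rad}

The Jacobson radical $\rad\A$ of a complex Banach algebra $\A$ is the
intersection of the kernels of its algebraically irreducible representations,
and $\A$ is called semisimple if $\rad\A=0$. Much of the structure theory
starts from this property. A commutative semisimple algebra is an algebra of
functions on its spectrum, which is the setting for the study of regular
weighted algebras in \cite{kuz-reg}. Without commutativity, semisimplicity
still implies that the complete algebra norm is unique up to equivalence
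\cite{johnson} and that all derivations are continuous \cite{js}.

Let us fix the terminology. A weight on a locally compact group $G$ is a
measurable function $w:G\to(0,\infty)$. For $1\le p<\infty$ we put
$\lpw=\{f: fw\in\L_p(G)\}$, with the norm $\|fw\|_p$ taken with respect to a
left Haar measure. We call this space an algebra if it is closed under
convolution. It is then a Banach algebra, after $w$ is multiplied by a
constant. For $p=1$ this happens exactly when $w$ is equivalent to a continuous
function with
$$
w(xy)\le w(x)w(y)
$$
\cite[th.~3.1]{kuz-inv}, and $\L_1^w(G)$ is then called a Beurling algebra.
The identity of $G$ is denoted by $e$, the indicator function of a set $S$ by
$I_S$, and the spectral radius by $\spr$.

The algebra $\L_1(G)$ is semisimple because it has a faithful
$*$-representation on a Hilbert space. A weighted algebra, however, need not be
closed under the involution, and need not act on $\L_2(G)$. Beurling algebras on
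abelian groups are semisimple nevertheless, see \cite{bd}. For non-abelian
groups the known result, in the form quoted in \cite{dj}, is the following.

\begin{tm}[{\cite[th.~7.13]{dl}}]\label{known}
Let $w$ be a submultiplicative weight on a discrete group $G$. If
$w(x^{-1})=w(x)$ for all $x$, or if $G$ is maximally almost periodic, then
$\L_1^w(G)$ is semisimple.
\end{tm}

Dales and de Jeu \cite{dj} call it ``a notorious open question'' whether these
assumptions can be dropped. On semigroups the corresponding statement is false,
already for the non-negative integers with the weight $\exp(-n^2)$.

Our main result (theorem \ref{main}) answers the question: {\it every algebra
$\lpw$, $1\le p<\infty$, on every discrete group is semisimple}. In the present
section we treat the much easier case of algebras contained in $\L_1(G)$, where
$G$ may be any locally compact group. This case serves as a model for the proof.
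We do not settle the remaining case of a non-discrete group and an algebra that
cannot be moved into $\L_1(G)$ by a character.

Three standard facts will be used, see \cite{dales}. The radical is a closed
ideal which contains every ideal consisting of quasinilpotent elements. The
radical of a full matrix algebra over $\A$ consists of the matrices with entries
in $\rad\A$. Finally,
\begin{equation}\label{sprrad}
\spr(a+F)=\spr(a)\qquad (a\in\A,\ F\in\rad\A).
\end{equation}

We combine \eqref{sprrad} with subharmonicity of the spectral radius, an idea
taken from the proofs of Johnson's theorem by Aupetit \cite{aupetit} and
Ransford \cite{ransford}. The two-constants theorem is needed in the following form.

\begin{lm}\label{circles}
Let $u_N$ be subharmonic functions on $\C$ which are bounded above on every
disc, uniformly in $N$, and let $u=\limsup u_N$. Let $0<r<1<R$ and
$\alpha,\beta\ge0$. If $u(\zeta)\le\alpha$ for $|\zeta|=r$ and
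$u(\zeta)\le\beta$ for $|\zeta|=R$, then
$$
u(1)\le\alpha+\beta\,\frac{\log(1/r)}{\log(R/r)}.
$$
In particular, if $u\le\alpha$ on $|\zeta|=r$ and $u$ is bounded above on $\C$,
then $u(1)\le\alpha$.
\end{lm}

\begin{proof}
Let $\nu$ be the harmonic measure of the annulus $r<|\zeta|<R$ at the point $1$.
The outer circle has measure $\log(1/r)/\log(R/r)$. We have
$u_N(1)\le\int u_N\,d\nu$, and Fatou's lemma gives $u(1)\le\int u\,d\nu$.
For the last statement let $R\to\infty$.
\end{proof}

\begin{tm}\label{inL1}
On any locally compact group, every algebra $\lpw\subset\L_1(G)$ is semisimple.
\end{tm}

\begin{proof}
Put $\A=\lpw$, and let $\lambda$ be the left regular representation. It is
faithful on $\L_1(G)$. If a bounded function $f$ vanishes outside a relatively
compact set on which $w(x)$ and $w(x^{-1})$ are bounded, then both $f$ and $f^*$
belong to $\A$. Such functions are dense in $\L_1(G)$. Hence $\lambda(\A)$ is
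dense in $C^*_r(G)$, and every self-adjoint element of $C^*_r(G)$ is a limit of
operators $\lambda(k)$ with $k=k^*\in\A$.

Suppose that $\rad\A\ne0$. The closure of $\lambda(\rad\A)$ is a nonzero closed
ideal of $C^*_r(G)$, so it contains a self-adjoint element of norm $2$.
Approximating this element within $1/3$, we find $F\in\rad\A$ and $k=k^*\in\A$ with
$$
\|\lambda(k-F)\|<2/3,\qquad \|\lambda(k)\|>5/3.
$$
Apply lemma \ref{circles} to
$u_N(\zeta)=N^{-1}\log\|\lambda(k-F+\zeta F)^N\|$. On a small circle around zero
$u\le0$. Homomorphisms do not increase the spectral radius, so \eqref{sprrad}
gives $u\le\log\spr(k)$ on $\C$. Therefore $u(1)\le0$, that is,
$\spr\lambda(k)\le1$. But $\lambda(k)$ is self-adjoint, and its spectral radius
equals its norm.
\end{proof}

\begin{cor}\label{amen}
A Beurling algebra $\L_1^w(G)$ on a locally compact group is semisimple if
$w\ge\chi$ for some continuous character $\chi:G\to(0,\infty)$. In particular,
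it is semisimple if $w\ge1$ or if $G$ is amenable.
\end{cor}

\begin{proof}
The map $f\mapsto\chi f$ is an isomorphism of $\L_1^w(G)$ onto
$\L_1^{w/\chi}(G)\subset\L_1(G)$. On an amenable group every continuous
submultiplicative weight majorizes a continuous positive character \cite{white}.
\end{proof}

In general no such character exists, and unitary representations are of no use.

\begin{ex}\label{brooks}
For a reduced word $x$ in the free group $F_2=\langle a,b\rangle$, let $\phi(x)$
be the number of occurrences of $b^{-1}a^{-1}$ in $x$ minus the number of
occurrences of $ab$. This is one of the quasimorphisms of Brooks \cite{brooks}.
It satisfies $|\phi(xy)-\phi(x)-\phi(y)|\le3$, so the weight $w=\exp(3+\phi)$ is
submultiplicative. For the commutator $c=aba^{-1}b^{-1}$ we have
$w(c^n)=\exp(3-n)$, $n\ge1$. Thus the point mass at $c$ has spectral radius less
than $1$ in $\L_1^w(F_2)$. It follows that no nonzero unitary or
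finite-dimensional representation of $F_2$ extends to this algebra (in the second
case because a commutator has determinant $1$). Now lift $w$ to $F_2\times S$,
where $S$ is the group of finitary permutations of an infinite set. Neither
theorem \ref{known} nor corollary \ref{amen} applies to the resulting algebra.
\end{ex}

\section{Construction of a critical weight}\label{sec-weight}

Here we construct a substitute for the character $\chi$ of corollary \ref{amen}.
It is a weight $h$ on $G$ which is multiplicative only on a certain subgroup $H$.
We shall see that for a suitable averaging of translates, a small perturbation
acts in the first order only through its restriction to $H$ (lemma \ref{first}).
On $H$ the character $h$ provides an involution, and this will allow us to
imitate the proof of theorem \ref{inL1}.

Passing to the stabilizer of a point in a minimal compact $G$-space is an idea
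from the theory of $C^*$-simple groups \cite{bkko}, which grew out of the
averaging argument of Powers \cite{powers}. Positive superharmonic functions at
the spectral radius and first return kernels are classical tools for random walks
\cite{woess}. Lemma \ref{return}(ii) is close in spirit to Kesten's theorem for
uniformly recurrent subgroups \cite{fraczyk}. Everything we need is proved below.

Throughout this section $G$ is a countable discrete group, $\delta_x$ is the
point mass at $x$, and $m:G\to(0,\infty)$ is a function whose convolution powers satisfy
\begin{equation}\label{crit}
\sup_{n\ge1}\, m^{*n}(e)^{1/n}=1.
\end{equation}
We do not assume that $m$ is summable or symmetric. Since
$m^{*(n+k)}(e)\ge m^{*n}(e)\,m^{*k}(e)>0$, the supremum in \eqref{crit} is also
the limit. For $u\ge0$ put
$$
Pu(x)=\sum_{g\in G}m(g)u(gx).
$$
A function $u:G\to[0,\infty)$ is called superharmonic if $Pu\le u$. In this case
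\begin{equation}\label{harnack}
m(g^{-1})\,u(x)\le u(gx)\le \frac{u(x)}{m(g)}\qquad(g,x\in G).
\end{equation}

Let $Y$ be the set of superharmonic functions $v$ with $v(e)=1$. They are
strictly positive and satisfy
\begin{equation}\label{subprob}
\sum_g m(g)v(g)\le1.
\end{equation}
By \eqref{harnack} and Fatou's lemma, $Y$ is a compact metrizable space in the
topology of pointwise convergence. For $v\in Y$ and $z\in G$ put
$$
v_z(x)=\frac{v(xz)}{v(z)}.
$$
Then $v_z\in Y$ and $(v_z)_y=v_{yz}$, so that $G$ acts on $Y$ by homeomorphisms.

We look for a closed invariant set $X\subset Y$ and a function $h\in X$ with two
properties. Here and below, neighborhoods are taken in $X$.
\begin{itemize}
\item[(a)] For every neighborhood $V$ of $h$ there is a finite set $L\subset G$
such that for each $x\in G$ we have $h_{lx}\in V$ with some $l\in L$.
\item[(b)] If $h_x=h$, then $v_x=v$ for all $v$ in some neighborhood of $h$.
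\end{itemize}

\begin{lm}\label{exist}
There exist $X$ and $h$ with properties {\rm(a)} and {\rm(b)}.
\end{lm}

\begin{proof}
We check first that $Y$ is not empty. For $0<\lambda<1$ let
$$
u_\lambda(x)=\sum_{n\ge0}\lambda^n m^{*n}(x^{-1}).
$$
The series converges because $m^{*n}(x^{-1})m(x)\le m^{*(n+1)}(e)\le1$, and
$Pu_\lambda\le\lambda^{-1}u_\lambda$. In particular
$u_\lambda(g)/u_\lambda(e)\le1/(\lambda m(g))$. Hence the functions
$u_\lambda/u_\lambda(e)$ converge pointwise along some sequence $\lambda\to1$.
By Fatou's lemma the limit belongs to $Y$.

Let $X$ be a minimal nonempty closed invariant subset of $Y$. The translates of
any nonempty open subset of $X$ cover $X$, and finitely many of them suffice.
This gives (a) for every $h\in X$. The sets $\{v\in X: v_x=v\}$, $x\in G$, are
closed, so their boundaries are nowhere dense. By Baire's theorem some $h\in X$
lies in none of these boundaries, and for this $h$ property (b) holds.
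\end{proof}

Fix such $X$ and $h$, and let $H=\{x\in G: h_x=h\}$. This is a subgroup, and
\begin{equation}\label{char}
h(zy)=h(z)h(y)\qquad(z\in G,\ y\in H).
\end{equation}
For a function $b$ on $G$ we put
$$
\|b\|_H=\sum_{x\in H}|b(x)|h(x),\qquad
\|b\|_*=\sup_{y\in G}\sum_{x\in G}|b(x)|h_y(x).
$$
The second quantity is the norm of the operator $\xi\mapsto |b|*\xi$ on
$\L_1^h(G)$, so it is submultiplicative. By \eqref{subprob},
\begin{equation}\label{norms}
\|b\|_H\le\|b\|_*\le\sup_x\frac{|b(x)|}{m(x)}.
\end{equation}

A path is a finite sequence $x_0,\dots,x_n$ in $G$, and its mass is
$\prod_{j<n}m(x_{j+1}x_j^{-1})$. Given a neighborhood $V$ of $h$, put
$$
Z=\{z\in G: h_z\in V\}.
$$
Note that $e\in Z$. For $z,z'\in Z$ let $Q(z',z)$ be the total mass of the paths
of length $n\ge1$ with $x_0=z$, $x_n=z'$ and $x_1,\dots,x_{n-1}\notin Z$. The
restriction of the matrix $Q$ to a subset $\Omega\subset Z$ is denoted by $Q_\Omega$.

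\begin{lm}\label{return}
{\rm(i)} For every superharmonic function $u$ and every $z\in Z$,
$$
\sum_{z'\in Z}Q(z',z)u(z')\le Pu(z).
$$

{\rm(ii)} For every $\delta>0$ there is a finite set $\Omega$,
$e\in\Omega\subset Z$, such that
\begin{equation}\label{loops}
Q_\Omega^N(e,e)\ge\exp(-\delta N)\quad\text{for infinitely many }N.
\end{equation}
\end{lm}

\begin{proof}
(i) Consider the paths that start at $z$ and are stopped at the first return to
$Z$ or at time $n$, whichever comes first. Let $\Sigma_n$ be the sum of their
masses multiplied by the values of $u$ at their endpoints. Then $\Sigma_1=Pu(z)$,
and $\Sigma_{n+1}\le\Sigma_n$ since $Pu\le u$. Discard the paths that have not
returned, and let $n\to\infty$. Taking $u=h$, we see also that the entries of $Q$
are finite.

(ii) It is enough to find $N\ge1$ with $Q^N(e,e)>\exp(-\delta N)$. Indeed, the
same inequality then holds for $Q_\Omega$ with a large finite $\Omega$, and it
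passes to all multiples of $N$.

Suppose there is no such $N$, and put $\lambda=\exp(-\delta/2)$. Let $u(x)$ be
the sum, over all paths $x=x_0,\dots,x_n=e$ of length $n\ge0$, of their masses
multiplied by $\lambda^{-k}$, where $k$ is the number of $j<n$ with $x_j\in Z$. Then
$$
u(e)=\sum_{N\ge0}\lambda^{-N}Q^N(e,e)<\infty.
$$
Separating the first step of a path, we get $u=Pu$ outside $Z$ and
$u\ge\lambda^{-1}Pu$ on $Z$. In particular $m(g)u(g)\le u(e)$ for all $g$. So $u$
is finite, positive and superharmonic, and $Pu\le u-(1-\lambda)I_Zu$.

Take $L$ from (a). Given $x$, choose $l\in L$ with $lx\in Z$. By \eqref{harnack},
$$
P^2u(x)\le Pu(x)-(1-\lambda)m(l)u(lx)\le c\,u(x),
$$
where $c=1-(1-\lambda)\min_{l\in L}m(l)m(l^{-1})<1$. Hence
$m^{*2n}(e)u(e)\le P^{2n}u(e)\le c^nu(e)$ for all $n$, which contradicts \eqref{crit}.
\end{proof}

We shall work in the auxiliary spaces
$$
E=\L_q^{h^s}(G),\qquad q\ge1,\quad s>0,\quad \sigma=qs\le1,
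$$
whose norm is written $\|\cdot\|_E$. For $\xi\in E$ we have
\begin{equation}\label{transl}
\|\delta_g*\xi\|_E^q=\sum_y h_y(g)^\sigma\,|\xi(y)h(y)^s|^q .
\end{equation}
By \eqref{harnack}, left translations are bounded on $E$. For $z\in G$ and
$u,v\in X$ put
$$
\Phi_z(\xi)=\sum_g m(g)h_z(g)^{1-s}\|\delta_g*\xi\|_E,\qquad
D(u,v)=\sum_g m(g)u(g)^{1-\sigma}v(g)^\sigma .
$$

\begin{lm}\label{holder}
For all $z\in G$ and $\xi\in E$,
\begin{equation}\label{Phi}
\Phi_z(\xi)^q\le\sum_y D(h_z,h_y)\,|\xi(y)h(y)^s|^q .
\end{equation}
We have $D\le1$, so $\Phi_z$ is a seminorm with $\Phi_z(\xi)\le\|\xi\|_E$. If
$\sigma<1$, then $\sup D<1$ on every compact subset of $X\times X$ that does not
meet the diagonal.
\end{lm}

\begin{proof}
The numbers $m(g)h_z(g)$ have sum at most $1$. H\"older's inequality with respect
to this measure gives
$$
\Phi_z(\xi)^q\le\sum_g m(g)h_z(g)\,\big(h_z(g)^{-s}\|\delta_g*\xi\|_E\big)^q,
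$$
and \eqref{Phi} follows from \eqref{transl}. Next, by \eqref{subprob},
$$
1-D(u,v)\ge\sum_g m(g)\big[(1-\sigma)u(g)+\sigma v(g)-u(g)^{1-\sigma}v(g)^\sigma\big].
$$
The terms on the right are non-negative and continuous in $(u,v)$, so their sum
is lower semicontinuous. If $\sigma<1$, the sum is strictly positive whenever
$u\ne v$. It therefore has a positive minimum on any compact set off the diagonal.
\end{proof}

If convolution with $|b|$ is bounded on $E$, for example if $b$ has finite
support, then the series $\sum|b|^{*n}*|\xi|/n!$ converges for $\xi\in E$. Hence
convolution with $\exp b=\sum b^{*n}/n!$ coincides on $E$ with the exponential of
the operator $\xi\mapsto b*\xi$.

\begin{lm}\label{first}
Let $\B$ be a uniformly bounded set of functions supported in a finite set
$S\subset G$, and let $\e>0$. Then there are exponents $q>1$, $s>0$ with $qs<1$,
a neighborhood $V$ of $h$ and a number $t>0$ such that
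$$
\Phi_z\big(\exp(\theta b)*\xi\big)\le\big(1+t(\|b\|_H+\e)\big)\|\xi\|_E
$$
whenever $b\in\B$, $\theta\in\C$, $|\theta|=t$, $h_z\in V$ and $\xi\in E$.
\end{lm}

\begin{proof}
For $b\in\B$ put $\beta=\beta(b)=\|b\|_H+\e/2$. Choose $s<1$ close to $1$ and a
small open neighborhood $W$ of $h$ so that
\begin{gather}
v_x\notin W\quad\text{for all } v\in W,\ x\in S\setminus H,\label{W1}\\
\sum_{x\in H}|b(x)|\sup_{v\in W}v(x)^s\le\beta(b)\quad\text{for all }b\in\B.\label{W2}
\end{gather}
Fix $q$ with $1<q<1/s$. Let $\Pi$ be the operator of multiplication by the
indicator function of $\{y: h_y\in W\}$ on $E$, let $\Pi'=1-\Pi$, and let
$B\xi=b*\xi$. There is a constant $C$ such that $\|B\|\le C$ and $\beta\le C$ for
all $b\in\B$. Since $h_{xy}=(h_y)_x$, condition \eqref{W1} gives
$\Pi(\delta_x*\Pi\xi)=0$ for $x\in S\setminus H$. Together with \eqref{transl}
and \eqref{W2} this shows that
\begin{equation}\label{corner}
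\|\Pi B\Pi\|\le\beta.
\end{equation}

Let $V$ be a neighborhood of $h$ with $\overline V\subset W$. Lemma \ref{holder},
applied to $\overline V\times(X\setminus W)$, gives $\gamma\in(0,1)$ such that
\begin{equation}\label{gap}
\Phi_z(\xi)^q\le\|\xi\|_E^q-\gamma\|\Pi'\xi\|_E^q\qquad(h_z\in V,\ \xi\in E).
\end{equation}
Choose $d\in(0,1)$ so small that
$$
(\beta+Cd)(1+2d)^{q-1}+C(2d)^{q-1}\le\beta+\e/4\quad\text{for all }\beta\in[0,C],
$$
and then $t>0$ so small that
$$
Ct\le d,\qquad C^2t\le\e/4,\qquad (1-\gamma d^q)^{1/q}+Ct\le1.
$$

Let $\|\xi\|_E=1$, $|\theta|=t$, $h_z\in V$, and put $\eta=\xi+\theta B\xi$. If
$\|\Pi'\xi\|_E\ge d$, then by \eqref{gap}
$$
\Phi_z(\eta)\le(1-\gamma d^q)^{1/q}+Ct\le1.
$$
If $\|\Pi'\xi\|_E<d$, then by \eqref{corner}
\begin{gather*}
\|\Pi\eta\|_E\le\|\Pi\xi\|_E+t(\beta+Cd)\le1+2d,\\
\|\Pi'\eta\|_E\le\|\Pi'\xi\|_E+tC\le2d.
\end{gather*}
Using the inequality $(x+y)^q\le x^q+qy(x+y)^{q-1}$, $x,y\ge0$, we obtain
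\begin{align*}
\|\eta\|_E^q&=\|\Pi\eta\|_E^q+\|\Pi'\eta\|_E^q\\
&\le1+qt\big[(\beta+Cd)(1+2d)^{q-1}+C(2d)^{q-1}\big]\le1+qt(\beta+\e/4).
\end{align*}
Thus in both cases $\Phi_z(\eta)\le1+t(\beta+\e/4)$. It remains to note that
$\|\exp(\theta B)\xi-\eta\|_E\le C^2t^2\le t\e/4$.
\end{proof}

\section{Semisimplicity on discrete groups}\label{sec-main}

The proof uses very little about the norm of $\lpw$. Let $G$ be a discrete group,
and let $\A$ be a Banach space of complex functions on $G$ with the following
properties.
\begin{itemize}
\item[(A)] If $f\in\A$ and $|g|\le|f|$, then $g\in\A$ and $\|g\|\le\|f\|$.
\item[(B)] The finitely supported functions belong to $\A$ and are dense in it.
\item[(C)] For $f,g\in\A$ the series defining $f*g$ converge absolutely,
$f*g\in\A$, and $\|f*g\|\le\|f\|\,\|g\|$.
\end{itemize}
Then $\A$ is a Banach algebra with unit $\delta_e$. Point evaluations are
continuous, since $|f(x)|\,\|\delta_x\|\le\|f\|$, and every $f\in\A$ has
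countable support.

\begin{lm}\label{major}
Let $G$ be countable and $f\in\A$. There is a function $m>0$ satisfying
\eqref{crit} such that $|f|/m$ tends to zero at infinity.
\end{lm}

\begin{proof}
By (A) and (B) there are finite sets $S_1\subset S_2\subset\dots$ with
$\|fI_{G\setminus S_n}\|\le2^{-n}$. Choose $c_x>0$ with
$\sum c_x\|\delta_x\|<\infty$, and put
$$
m_0=\sum_{x\in G}c_x\delta_x+\sum_{n\ge1}|f|\,I_{G\setminus S_n}\in\A.
$$
Then $m_0>0$, and $m_0\ge n|f|$ outside $S_n$. By (C) the number
$\Lambda=\sup_n m_0^{*n}(e)^{1/n}$ is finite. Take $m=m_0/\Lambda$.
\end{proof}

In the next two lemmas $G$ is countable, and $m$, $X$, $h$, $H$, $V$, $Z$, $Q$ are
as in section \ref{sec-weight}. Let $\Omega$ be a finite set with
$e\in\Omega\subset Z$. To a family $\bb=(b_z)_{z\in\Omega}$ of elements of $\A$ we
attach an $\Omega\times\Omega$ matrix over $\A$,
$$
T(\bb)_{z',z}=Q(z',z)\;\delta_{z'z^{-1}}*\exp b_z,
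$$
and the numbers
$$
\phi_N(\bb)=\big(T(\bb)^N\big)_{e,e}(e),\qquad
\rho(\bb)=\limsup_{N\to\infty}\frac1N\log|\phi_N(\bb)|.
$$
For $F\in\A$ we write $\bb+F$ for the family $(b_z+F)$. Fix a Banach algebra norm
on the matrices. Then $|\phi_N(\bb)|\le C\|T(\bb)^N\|$ with $C$ independent of $N$
and $\bb$, and so
\begin{equation}\label{rhospr}
\rho(\bb)\le\log\spr T(\bb).
\end{equation}
For the same reason, when $\bb$ runs over a complex line, the functions
$N^{-1}\log|\phi_N|$ are bounded above on discs uniformly in $N$. They are
subharmonic because the $\phi_N$ are entire. Thus lemma \ref{circles} applies to $\rho$.

We begin with upper estimates for $\rho$.

\begin{lm}\label{upper}
{\rm(i)} Let $E=\L_q^{h^s}(G)$, where $q\ge1$, $s>0$, $qs\le1$. Suppose that for
every $z\in\Omega$ convolution with $|b_z|$ is bounded on $E$, and
$$
\Phi_z\big((\exp b_z)*\xi\big)\le\exp(\alpha)\,\|\xi\|_E\qquad(\xi\in E).
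$$
Then $\rho(\bb)\le\alpha$.

{\rm(ii)} If $F\in\rad\A$ and $\|F\|_*<\infty$, then for every family $\bb$
$$
\rho(\bb+F)\le\max_{z\in\Omega}\|b_z\|_* .
$$
\end{lm}

\begin{proof}
(i) Fix $z\in\Omega$ and $\eta\in E$, and put
$u(x)=h(x)^{1-s}\|\delta_{xz^{-1}}*\eta\|_E$. By lemma \ref{holder},
$$
Pu(x)=h(x)^{1-s}\,\Phi_x(\delta_{xz^{-1}}*\eta)\le u(x).
$$
Lemma \ref{return}(i) now gives
$$
\sum_{z'\in\Omega}Q(z',z)\,h(z')^{1-s}\|\delta_{z'z^{-1}}*\eta\|_E
\le h(z)^{1-s}\,\Phi_z(\eta).
$$
Apply this with $\eta=(\exp b_z)*\xi_z$ and sum over $z$. We see that $T(\bb)$ has
norm at most $\exp\alpha$ on the space of columns $(\xi_z)\in E^\Omega$ with the
norm $\sum_z h(z)^{1-s}\|\xi_z\|_E$. The $e$-th column of $T(\bb)^N$ is obtained by
applying this operator $N$ times to the $e$-th column of the identity matrix,
which has norm $1$. Since $h(e)=1$, it follows that $|\phi_N(\bb)|\le\exp(\alpha N)$.

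(ii) Part (i) with $q=s=1$, together with $\Phi_z\le\|\cdot\|_E$, shows that
$$
\rho(\bb+\zeta F)\le\max_z\|b_z\|_*+|\zeta|\,\|F\|_*\qquad(\zeta\in\C).
$$
On the other hand, the entries of $T(\bb+\zeta F)-T(\bb)$ lie in $\rad\A$. By
\eqref{rhospr} and \eqref{sprrad}, $\rho(\bb+\zeta F)\le\log\spr T(\bb)$ for all
$\zeta$. Lemma \ref{circles} gives $\rho(\bb+F)\le\max_z\|b_z\|_*+r\|F\|_*$ for
every $r\in(0,1)$.
\end{proof}

The lower estimate takes the place of the equality between the norm and the
spectral radius of a self-adjoint operator. Like Sinclair's theorem on hermitian
elements \cite{sinclair}, it comes down to an inequality of Bernstein type.

\begin{lm}\label{lower}
Let $\kappa$ be a finitely supported function with
$\kappa(x^{-1})=\overline{\kappa(x)}$, and suppose that $v_x=v$ for all $v\in V$
and $x\in\supp\kappa$. Let $\bk$ be the family of the pointwise quotients
$k_z=\kappa/h_z$, $z\in\Omega$. Suppose that \eqref{loops} holds, and that for some
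$t>0$ and $\alpha\ge0$ we have $\rho(\theta\bk)\le\alpha$ whenever $|\theta|=t$. Then
$$
\kappa(e)\le\frac{4(\alpha+\delta)}{\pi t}.
$$
\end{lm}

\begin{proof}
Put $k'_z=\delta_{z^{-1}}*k_z*\delta_z$ and
$\kappa'_z=\delta_{z^{-1}}*\kappa*\delta_z$. Multiplying the matrices, we get
\begin{equation}\label{expand}
\phi_N(\theta\bk)=\sum\ \prod_{j=0}^{N-1}Q(z_{j+1},z_j)\cdot
\big[\exp(\theta k'_{z_{N-1}})*\dots*\exp(\theta k'_{z_0})\big](e),
\end{equation}
where the sum is over $z_0,\dots,z_N\in\Omega$ with $z_0=z_N=e$.

Let $x\in\supp\kappa$ and $z\in\Omega$. Then $h_{xz}=h_z$, so $y=z^{-1}xz$ belongs
to $H$, and by \eqref{char}
$$
h(y)=h(zy)/h(z)=h(xz)/h(z)=h_z(x).
$$
This means that $k'_z$ is supported in $H$ and $hk'_z=\kappa'_z$. For functions
supported in $H$, multiplication by $h$ preserves convolution and the value at $e$.
Comparing the Taylor coefficients in $\theta$, we may therefore replace each $k'_z$
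in \eqref{expand} by $\kappa'_z$, the exponentials being now taken in $\L_1(G)$.

Convolution with $\kappa'_z$ is self-adjoint on $\L_2(G)$. So for imaginary $\theta$
the value at $e$ in \eqref{expand} is a diagonal coefficient of a unitary operator.
Also $\kappa'_z(e)=\kappa(e)$. Hence the entire function
$\psi_N(\theta)=\phi_N(\theta\bk)/Q_\Omega^N(e,e)$ satisfies
$$
\psi_N(0)=1,\qquad\psi_N'(0)=N\kappa(e),\qquad
|\psi_N(\theta)|\le1\ \text{ if }\operatorname{Re}\theta=0.
$$

Let $U$ be the harmonic function in the disc $|\theta|<t$ with boundary values
$\log^+|\psi_N(\theta)|$ on the right semicircle and $-\log^+|\psi_N(-\bar\theta)|$
on the left one. These values are continuous, and by symmetry $U=0$ on the imaginary
axis. By the maximum principle $\log|\psi_N|\le U$ in the right half-disc. Both sides
vanish at $0$. Comparing their derivatives along the positive axis and using the
Poisson formula, we obtain
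$$
N\kappa(e)\le\frac2{\pi t}\int_{-\pi/2}^{\pi/2}
\log^+\big|\psi_N(t\exp i\tau)\big|\,\cos\tau\,d\tau .
$$
Divide by $N$, and let $N\to\infty$ through the values given by \eqref{loops}. Along
this sequence the functions $N^{-1}\log^+|\psi_N|$ are uniformly bounded on the
circle, and their upper limit is at most $\alpha+\delta$. Fatou's lemma completes
the proof.
\end{proof}

\begin{tm}\label{solid}
Every algebra $\A$ with properties {\rm(A)--(C)} on a discrete group $G$ is semisimple.
\end{tm}

\begin{proof}
Suppose that $\rad\A\ne0$. The radical is invariant under translations, so it
contains a function $f$ with $f(e)=1$. The functions in $\A$ supported in the
countable subgroup generated by $\supp f$ form a closed subalgebra $\A_0$ with
properties (A)--(C). Its ideal $\A_0\cap\rad\A$ consists of quasinilpotent elements,
so $f\in\rad\A_0$. We may thus assume that $G$ is countable.

Take $m$ from lemma \ref{major}, and $X$, $h$ from lemma \ref{exist}. By
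\eqref{norms}, $\|f\|_H\le\|f\|_*<\infty$, and $f$ is the limit of its restrictions
to finite sets in the norm $\|\cdot\|_*$. Put $\e=1/10$.

{\it An element of the radical which is almost self-adjoint on $H$.}
Let $c$ be the restriction of $f$ to a finite subset of $H$ which contains $e$ and
is so large that $\|f\|_H\|f-c\|_H\le\e$. With the usual involution
$g^*(x)=\overline{g(x^{-1})}$, put
$$
a=(hc)^*/h,\qquad \kappa=(hc)^**(hc),\qquad F=a*f .
$$
The functions $a$ and $\kappa$ have finite supports contained in $H$. We have
$\kappa=\kappa^*$ and
\begin{equation}\label{kappa}
\kappa(e)=\sum_x|h(x)c(x)|^2\ge1.
\end{equation}
By \eqref{char}, $a*c=\kappa/h$. The restriction of $a*(c-f)$ to $H$ depends only
on the restriction of $c-f$ to $H$, and $\|a\|_H=\|c\|_H\le\|f\|_H$. Therefore
\begin{equation}\label{close}
\|\kappa/h-F\|_H\le\|a\|_H\|c-f\|_H\le\e.
\end{equation}
Moreover, $F\in\rad\A$, $\|F\|_*<\infty$, and $F$ is a limit of finitely supported
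functions in the norm $\|\cdot\|_*$.

{\it Choice of the parameters.}
The order of the following choices is essential. Put
$$
K=1+\sup_{v\in X}\|\kappa/v\|_*,\qquad r=\frac{\e}{1+\|F\|_H}.
$$
The number $K$ is finite by \eqref{harnack} and \eqref{norms}. Choose $R>1$, and then
a finitely supported function $F_0$, so that
\begin{equation}\label{RF}
K\,\frac{\log(1/r)}{\log(R/r)}\le\e,\qquad \|F-F_0\|_*\le\frac{\e}{R+1}.
\end{equation}
Apply lemma \ref{first} to $\e$ and the set
$$
\B=\{\kappa/v+(\zeta-1)F_0:\ v\in X,\ |\zeta|=r\}.
$$
We obtain $q$, $s$, $V$ and $t$. The conclusion of the lemma remains true for any
smaller neighborhood. By (b) and continuity we may therefore assume that for all $v\in V$
\begin{equation}\label{V}
v_x=v\quad(x\in\supp\kappa),\qquad \|\kappa/v-\kappa/h\|_H\le\e.
\end{equation}
Finally, take $\Omega$ from lemma \ref{return}(ii) for this $V$ and $\delta=\e t$.
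Let $\bk$ be the family $k_z=\kappa/h_z$, $z\in\Omega$.

{\it Estimates on two circles.}
Fix $\theta$ with $|\theta|=t$, and consider
$$
u(\zeta)=\rho\big(\theta\,(\bk+(\zeta-1)F_0)\big).
$$
Let $|\zeta|=r$. For $z\in\Omega$ the function $k_z+(\zeta-1)F_0$ belongs to $\B$.
By \eqref{close}, \eqref{RF} and \eqref{V},
\begin{align*}
\|k_z+(\zeta-1)F_0\|_H\le{}&\|k_z-\kappa/h\|_H+\|\kappa/h-F\|_H\\
&+\|F-F_0\|_H+r\|F_0\|_H\le4\e.
\end{align*}
Lemmas \ref{first} and \ref{upper}(i) give $u(\zeta)\le5\e t$.

Now let $|\zeta|=R$. We write
$$
k_z+(\zeta-1)F_0=\big[k_z+(\zeta-1)(F_0-F)\big]+(\zeta-1)F.
$$
By \eqref{RF} the function in brackets has $\|\cdot\|_*$-norm at most $K$, and the
last term lies in the radical. Lemma \ref{upper}(ii) gives $u(\zeta)\le Kt$.

By lemma \ref{circles} and \eqref{RF},
$$
\rho(\theta\bk)=u(1)\le6\e t.
$$
This holds for every $\theta$ with $|\theta|=t$. So lemma \ref{lower} yields
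$$
\kappa(e)\le\frac{4(6\e t+\e t)}{\pi t}=\frac{2.8}{\pi}<1,
$$
which contradicts \eqref{kappa}.
\end{proof}

On a discrete group an algebra $\lpw$ with $p<\infty$ has properties (A)--(C), once
the weight is multiplied by a constant. We have thus proved the main result.

\begin{tm}\label{main}
Let $G$ be a discrete group and $1\le p<\infty$. Every algebra $\lpw$ is semisimple.
In particular, the Beurling algebra $\L_1^w(G)$ is semisimple for every
submultiplicative weight $w:G\to(0,\infty)$.
\end{tm}

The theorems of Johnson \cite{johnson} and of Johnson and Sinclair \cite{js} on
semisimple Banach algebras now apply with no condition on the group or the weight.

\begin{cor}
Let $\A=\lpw$, $1\le p<\infty$, be an algebra on a discrete group. Every homomorphism
of a Banach algebra onto $\A$ and every derivation of $\A$ is continuous. All
complete algebra norms on $\A$ are equivalent.
\end{cor}

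\begin{thebibliography}{99}

\bibitem{aupetit}
Aupetit B. The uniqueness of the complete norm topology in Banach algebras and
Banach Jordan algebras. {\it J. Funct. Anal.} {\bf 47} (1982), 1--6.

\bibitem{bd}
Bhatt S. J., Dedania H. V. A Beurling algebra is semisimple: an elementary proof.
{\it Bull. Austral. Math. Soc.} {\bf 66} (2002), 91--93.

\bibitem{bkko}
Breuillard E., Kalantar M., Kennedy M., Ozawa N. $C^*$-simplicity and the unique
trace property for discrete groups. {\it Publ. Math. IH\'ES} {\bf 126} (2017), 35--71.

\bibitem{brooks}
Brooks R. Some remarks on bounded cohomology. In: {\it Riemann surfaces and related
topics}, Ann. of Math. Stud. {\bf 97}, Princeton, 1981, 53--63.

\bibitem{dales}
Dales H. G. {\it Banach algebras and automatic continuity}. Oxford: Clarendon Press, 2000.

\bibitem{dj}
Dales H. G., de Jeu M. Lattice homomorphisms in harmonic analysis. arXiv:1812.11833.

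\bibitem{dl}
Dales H. G., Lau A. T.-M. The second duals of Beurling algebras.
{\it Mem. Amer. Math. Soc.} {\bf 177} (2005), no.~836.

\bibitem{fraczyk}
Fraczyk M. Kesten's theorem for uniformly recurrent subgroups. arXiv:1801.09132.

\bibitem{johnson}
Johnson B. E. The uniqueness of the (complete) norm topology.
{\it Bull. Amer. Math. Soc.} {\bf 73} (1967), 537--539.

\bibitem{js}
Johnson B. E., Sinclair A. M. Continuity of derivations and a problem of Kaplansky.
{\it Amer. J. Math.} {\bf 90} (1968), 1067--1073.

\bibitem{kuz-inv}
Kuznetsova Yu. N. Invariant weighted algebras $\L_p^w(G)$. arXiv:0707.0009.

\bibitem{kuz-reg}
Kuznetsova Yu. N. Constructions of regular algebras $\L_p^w(G)$. arXiv:0802.4333.

\bibitem{powers}
Powers R. T. Simplicity of the $C^*$-algebra associated with the free group on two
generators. {\it Duke Math. J.} {\bf 42} (1975), 151--156.

\bibitem{ransford}
Ransford T. J. A short proof of Johnson's uniqueness-of-norm theorem.
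{\it Bull. London Math. Soc.} {\bf 21} (1989), 487--488.

\bibitem{sinclair}
Sinclair A. M. The norm of a hermitian element in a Banach algebra.
{\it Proc. Amer. Math. Soc.} {\bf 28} (1971), 446--450.

\bibitem{white}
White M. C. Characters on weighted amenable groups.
{\it Bull. London Math. Soc.} {\bf 23} (1991), 375--380.

\bibitem{woess}
Woess W. {\it Random walks on infinite graphs and groups}. Cambridge Univ. Press, 2000.

\end{thebibliography}
\end{document}
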